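# Dimension-free stability of the isoperimetric, concentration and isodiametric inequalities in space forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to an absolute factor, the best constant in the quantitative isoperimetric inequality in $\mathbb R^n$, $S^n$ and $H^n$, for every dimension and every volume. In $\mathbb R^n$, the squared Fraenkel asymmetry is at most $Cn$ times the isoperimetric deficit. We deduce stability theorems for the concentration and isodiametric inequalities in all three geometries, with optimal exponents and constants of optimal order.

## 1. Introduction

Let $M$ be $\mathbb R^n$, $S^n$ or $H^n$, with $n\ge2$, and put $m=n-1$. Let $s(t)$ be $t$, $\sin t$ or $\sinh t$ respectively, and let $\operatorname{ct}=s'/s$. A closed ball $B_t(o)$ has perimeter $p(t)=|S^m|s(t)^m$ and volume $V(t)=\int_0^tp$.

For $0<|E|<|M|$, define the volume radius $r(E)$ by $V(r(E))=|E|$, and put
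$$a(E)=\min_{o\in M}\frac{|E\,\Delta\, B_{r(E)}(o)|}{p(r(E))}.$$
This is the Fraenkel asymmetry, normalized as a length. We write $P(E)$ for the perimeter and $E^t$ for the closed $t$-neighbourhood of $E$.

The classical inequalities are:

- isoperimetry: $P(E)\ge p(r(E))$;
- concentration: $r(E^t)\ge r(E)+t$ if $E^t\ne M$;
- the isodiametric inequality: $r(E)\le\frac12\operatorname{diam}E$, where $\operatorname{diam}E<\pi$ on $S^n$.

Unless stated otherwise, **the constants $c,C$ and those implicit in $\lesssim,\asymp,O(\cdot)$ are absolute.**

### Previous results

*Isoperimetry.* Fusco, Maggi and Pratelli [FuMP] proved in $\mathbb R^n$ that
$$\min_{|B|=|E|}\Big(\frac{|E\Delta B|}{|E|}\Big)^2\le C_n\Big(\frac{P(E)}{P(B)}-1\Big),\tag{1}$$
where $B$ ranges over balls. The best bounds on $C_n$ that I know come from the anisotropic theory. They are $O(n^{8.5})$ for general sets [FiMP], and $O(n^5)$ for convex sets, by [KM] combined with the recent bound on the KLS constant [SZ].

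Quadratic stability, even for a stronger notion of asymmetry, is known on $S^n$ with a constant depending on $n$ [BDF]. On $H^n$ it is known with a constant depending on $n$ and on an upper bound for the volume [BDS]. A dimension-free estimate is known in Gauss space [BBJ].

*Concentration and diameter.* In $\mathbb R^n$, quadratic stability with dimension-dependent constants is due to Figalli, Maggi and Mooney [FMM] for concentration, and to Maggi, Ponsiglione and Pratelli [MPP] for the diameter. In $H^n$, and in $S^n$ for diameters below $\pi/2$, Böröczky and Sagmeister [BS] proved isodiametric stability in the Hausdorff distance with exponent $2/(3n+2)$. They noted that the exponent cannot exceed $2/(n+1)$.

### New results

**Theorem 1.** Every set $E\subset M$ of finite perimeter and volume radius $r$ satisfies
$$\frac{P(E)}{p(r)}-1\ \ge\ c\,\frac{n}{s(r)^2}\,a(E)^2 .$$
In particular, (1) holds with $C_n=Cn$.

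**Theorem 2.** If $E\subset M$ is compact with volume radius $r>0$, and $E^\rho\neq M$, then
$$r(E^\rho)-r-\rho\ \ge\ c\min\Big\{a(E),\ \frac{n\,s(\rho)}{s(r)s(r+\rho)}\,a(E)^2\Big\}.$$

**Theorem 3.** Let $X\subset M$ be measurable with $\operatorname{diam}X\le2R$ and $|X|\ge(1-\varepsilon)V(R)$, where $R<\pi/2$ on $S^n$. Then, for some $o\in M$,
$$|X\Delta B_R(o)|\le C\sqrt{\varepsilon/\lambda}\;V(R).$$
Here $\lambda=1$ in $\mathbb R^n$ and $H^n$, and $\lambda=\min\{1,\sqrt n\cos R\}$ in $S^n$.

For every $M$, $n$ and choice of radii, the quadratic rates and their coefficients are optimal up to an absolute factor (Section 8).

**Corollary 4.** In Theorem 3, for sufficiently small $\varepsilon$, there is $o$ with $X\subset B_{R+h}(o)$ and $B_{R-h}(o)\subset\operatorname{conv}X$, where
$$h=C(M,n,R)\cdot\begin{cases}\varepsilon^{1/2}&n=2,\\ (\varepsilon\log\frac1\varepsilon)^{1/2}&n=3,\\ \varepsilon^{2/(n+1)}&n\ge4.\end{cases}$$

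These are the optimal Euclidean rates of [MPP]. For $n\ge4$ they close the gap left in [BS].

**Corollary 5.** Let $\gamma$ be the standard Gaussian measure on $\mathbb R^k$, and let $H$ range over the half-spaces with $\gamma(H)=\gamma(E)\in(0,1)$. Then
$$\min_H\gamma(E\Delta H)^2\le C\,P_\gamma(H)\big(P_\gamma(E)-P_\gamma(H)\big).$$

This removes the factor $1+\operatorname{dist}(0,\partial H)^2$ from the corresponding estimate in [BBJ].

### Method

We first replace $E$ by a nearby set $F$ of almost constant mean curvature, in the spirit of the selection principle [CL]. We never show that $\partial F$ is a graph, since the regularity estimates needed for that depend on $n$.

Instead, the Heintze–Karcher inequality shows that suitable functions of the distance to $\partial F$ are almost extremal in an $L^2$ Sobolev or logarithmic Sobolev inequality. The stability theorem of Dolbeault, Esteban, Figalli, Frank and Loss [DEFFL] then applies. One regime on the sphere needs a separate Hessian estimate.

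## 2. Preliminaries

The natural length scale at radius $t$ is
$$\ell(t)=\frac{s(t)}{\sqrt m+m|s'(t)|}.$$
It satisfies $m\ell^2\le s^2$ and $m\ell|\operatorname{ct}|\le1$.

If $|u|\le\ell(t)/2$, then $s(t+u)/s(t)=s'(u)+\operatorname{ct}(t)s(u)$ differs from $1$ by at most $2/(3m)$. It follows that $s$, $p$ and $\ell$ change by bounded factors on this interval. Hence $V\gtrsim p\ell$, and $V$ also changes by a bounded factor there.

If $\operatorname{ct}(t)\ge0$, then $(\log p)''\le-m/s(t)^2$ on $(0,t]$, which gives $V(t)\asymp p(t)\ell(t)$. Taking complements on the sphere when necessary, we obtain $a(E)\lesssim\ell(r(E))$ for every $E$. We use these facts freely.

**Lemma 6.** Let $G$ be compact with volume radius $r$. If $|G^t\setminus B_{r+t}(o)|\le b\,p(r+t)$ and $b\le c\,\ell(r+t)$, then $a(G)\lesssim b$.

*Proof.* The set $(G\cup B_r(o))^t=G^t\cup B_{r+t}(o)$ has volume radius at most $r+t+Cb$ and is not all of $M$. By concentration, $r(G\cup B_r(o))\le r+Cb$. This proves the claim if $Cb\le\ell(r)/2$. Otherwise use $a(G)\lesssim\ell(r)$. ∎

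We use two consequences of [DEFFL, Theorem 1.1 and Corollary 1.2]. In both, $\alpha\le1$.

**(S)** Let $d\ge3$ and $q=2d/(d-2)$, and give $S^d$ its uniform probability measure. If $0\le u\in H^1(S^d)$ and
$$Q(u):=\|u\|_q^{-2}\int\Big(\frac{4}{d(d-2)}|\nabla u|^2+u^2\Big)\le1+\frac{\alpha^2}d,$$
then $\|u^q-A(1-z\cdot y)^{-d}\|_1\lesssim\alpha\|u^q\|_1$ for some $A\ge0$ and $|z|<1$.

**(LS)** If $f$ is a probability density with respect to $\gamma$ and
$$\int\Big(\frac{|\nabla f|^2}{2f}-f\log f\Big)d\gamma\le\alpha^2,$$
then $\|f-Ae^{z\cdot x}\|_{L^1(\gamma)}\lesssim\alpha$ for some $A\ge0$ and $z$.

Indeed, the cited results put $u$ within relative distance $C\alpha$ of an extremal in $L^q$, and likewise $\sqrt f$ in $L^2(\gamma)$. Hölder's inequality gives the stated forms, since $q\le6$.

## 3. Reduction to almost constant mean curvature

It suffices to prove Theorem 1 on $S^n$ and $H^n$. For bounded $E\subset\mathbb R^n$, apply the spherical result to $\exp_o(\delta E)$ and let $\delta\to0$. Unbounded sets are handled by intersecting with large balls.

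Call a compact set $F$ *regular* if:

- $\partial F$ is the union of a closed $\mathcal H^m$-null set and a smooth hypersurface $\Sigma$ with $F$ on one side;
- every point of $\partial F$ that is nearest to some point of $M\setminus\partial F$ lies in $\Sigma$.

Let $\nu$ be the outer normal of $\Sigma$, $\kappa_i$ the principal curvatures, and $H=\sum\kappa_i$.

**Proposition 7.** There is an absolute $\alpha_0>0$ with the following property. Let $F$ be a regular set in $S^n$ or $H^n$, with $r=r(F)$ and $\ell=\ell(r)$. Suppose that $0<\alpha\le\alpha_0$ and
$$H=m\operatorname{ct}(r+\xi)\ \text{ with }|\xi|\le\alpha\ell\ \text{ on }\Sigma,\qquad \frac{P(F)}{p(r)}-1\le\frac{m\alpha^2\ell^2}{s(r)^2}.\tag{2}$$
Then $a(F)\lesssim\alpha\ell$.

*Proof of Theorem 1 from Proposition 7.* Let $I=p\circ V^{-1}$, which is concave, and put $D(G)=P(G)-I(|G|)\ge0$. Suppose that
$$D(E)\le\eta\, b\,p(r),\qquad\text{where } b>0,\quad \eta=mb/s(r)^2.$$
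We must show that $a(E)\lesssim b$, so we may assume $b\le c\ell(r)$.

Choose $\chi\in C_c^\infty(M;[0,1])$ with $\|\chi-1_E\|_1\le bp(r)$, and minimize
$$D(G)+\eta\|1_G-\chi\|_1=D(G)+\eta\int_G(1-2\chi)+\eta\int\chi$$
over all sets of finite volume.

A minimizing sequence has bounded volume and perimeter, so a subsequence converges locally to a set $F$. Suppose that volume $w$ escapes to infinity. Cutting along large spheres shows that the lower limit of the perimeters is at least $P(F)+I(w)$. Since $I(|F|+w)\le I(|F|)+I(w)$, the set $F$ is a minimizer.

Comparison with $E$ gives
$$D(F)\le2\eta bp(r),\qquad |E\Delta F|\le3bp(r),\qquad r(F)=r+O(b).$$

As $I$ is smooth near $|F|$, the set $F$ minimizes perimeter under small perturbations, up to an error proportional to the volume of the perturbation. The regularity theory of almost minimizers [T; M, Part III] applies. It shows that $F$ is bounded and that $\partial F$ is $C^{1,\beta}$ outside a closed $\mathcal H^m$-null set.

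On the regular part, the Euler equation is
$$H=m\operatorname{ct}(r(F))+\eta(2\chi-1),$$
so this part is smooth. At a boundary point touched by a ball, every tangent cone is area minimizing and lies in a half-space. It is therefore flat, and the point is regular (as in [G]). Thus $F$ is regular. Only these qualitative conclusions of the theory are used.

Now (2) holds with $\alpha\ell=Cb$. Hence $a(F)\lesssim b$, and so $a(E)\lesssim b$. ∎

Sections 4–6 prove Proposition 7. On the sphere we take complements to arrange $r\le\pi/2$.

## 4. The distribution of the distance function

Let $\tau$ be $r$ plus the signed distance to $\partial F$, taken negative inside $F$. Put $F_t=\{\tau\le t\}$. Comparing volumes of inscribed balls shows that $\tau\ge0$, and that $\tau\le\pi$ on the sphere. Define
$$\varrho=r+\xi,\qquad d\sigma=\frac{d\mathcal H^m}{p(\varrho)}\ \text{ on }\Sigma,\qquad\sigma_0=\sigma(\Sigma).$$
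Extend $p$ by zero outside its natural interval.

Up to the cut point, the normal exponential map has Jacobian
$$\prod_i\big(s'(t)+\kappa_is(t)\big)\le\frac{p(\varrho+t)}{p(\varrho)},$$
by the arithmetic–geometric mean inequality. This gives the Heintze–Karcher inequality [HK]: for $f\ge0$,
$$\int_Mf(\tau)\le\int_\Sigma\int f(t-\xi)\,p(t)\,dt\,d\sigma.\tag{3}$$

**Lemma 8.** We have $\sigma_0\le1+C\alpha^2$. If $M=S^n$, or $M=H^n$ and $r\le1$, then moreover
$$\sigma_0=1+O(\alpha^2),\qquad\int\xi\,d\sigma=O(\alpha^2\ell).\tag{4}$$

*Proof.* Let $\bar\xi$ be the mean of $\xi$ with respect to area, and put $q=V/p$. Direct differentiation gives $(pq')'=mV/s^2$. Integrating from $0$, we find at every radius that
$$q'\gtrsim m\ell q/s^2,\qquad\text{and hence}\qquad |q''|\le m|\operatorname{ct}|\,q'+mq/s^2\lesssim q'/\ell.$$
By (3) and Taylor's formula,
$$V(r)\le\int_\Sigma q(\varrho)\,d\mathcal H^m\le P(F)\big[q(r)+q'(r)(\bar\xi+C\alpha^2\ell)\big].$$
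Together with (2), this gives $\bar\xi\ge-C\alpha^2\ell$. Also,
$$d\sigma=\big(1-m\operatorname{ct}(r)\xi+O(\alpha^2)\big)\frac{d\mathcal H^m}{P(F)}.\tag{5}$$
The first assertion follows, since $\operatorname{ct}(r)\ge0$.

For (4), it remains to prove $\bar\xi\le C\alpha^2\ell$. On the sphere, apply the lower bound for $\bar\xi$ to the complement of $F$. On $H^n$, concentration and (3) give $V(t)\le|F_t|\le\int V(t+\xi)\,d\sigma$ for $t\ge r$. Letting $t\to\infty$, we obtain
$$1\le\int e^{m\xi}d\sigma=1-m(\coth r-1)\bar\xi+O(\alpha^2).$$
For $r\le1$ we have $m(\coth r-1)\asymp1/\ell$, which completes the proof. ∎

Write $d_o=d(o,\cdot)$.

**Lemma 9.** Assume (4). Let $\phi>0$ be smooth on $\mathbb R$ and decreasing on $[0,\operatorname{diam}M)$, with $J=\int\phi\, p<\infty$. Suppose that:

1. for some $|k|\lesssim1/\ell$ and all $|x|\le\alpha\ell$, we have $\int\phi(t-x)p(t)\,dt=J(1+kx+O(\alpha^2))$;
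2. $\int_B\phi(d_o)\lesssim\alpha^2J$, where $B$ is the ball about $o$ of volume $\alpha^2V(r)$;
3. $\int_T|\phi'|\,p\gtrsim J/\ell$ for a set $T$ of radii $t\ge r$ on which $\ell(t)\gtrsim\ell$.

Then $\int_M\phi(\tau)=J(1+O(\alpha^2))$. If also $\|\phi(\tau)-g\|_1\lesssim\alpha J$ for a nonincreasing function $g\geq0$ of some $d_o$, then $a(F)\lesssim\alpha\ell$.

*Proof.* By (3), (4) and hypothesis 1,
$$\int|\phi'|\big(|F_t|-V(t)\big)dt=\int_M\phi(\tau)-J\le C\alpha^2J.$$
For $t\ge r$ we have $|F_t|\ge V(t)$. For $t<r$, (3) gives
$$|F_t|\ge V(r)-\int\big[V(r+\xi)-V(t+\xi)\big]d\sigma\ge V(t)-C\alpha^2V(r).$$
The last step uses (4), Taylor's formula, and the bound $V''\ge-Cp(r)/\ell$ on $(-\infty,r+\alpha\ell]$.

Thus $(V(t)-|F_t|)_+\lesssim\min\{V(t),\alpha^2V(r)\}$. By hypothesis 2 and the layer-cake formula,
$$\int|\phi'|\,\big||F_t|-V(t)\big|\,dt\lesssim\alpha^2J.$$
This proves the first claim.

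The last integral is the $L^1$ distance between $\phi(d_o)$ and the symmetric decreasing rearrangement of $\phi(\tau)$ about $o$. Rearrangement is an $L^1$ contraction and fixes $g$. Therefore
$$\int|\phi'|\,|F_t\Delta B_t(o)|\,dt=\|\phi(\tau)-\phi(d_o)\|_1\lesssim\alpha J.$$
By hypothesis 3, some $t\in T$ satisfies $|F_t\Delta B_t(o)|\lesssim\alpha\ell\, p(t)$. Apply Lemma 6. ∎

## 5. The sphere

In this section all volumes and areas are divided by $|S^n|$. Put
$$v=V(r),\qquad\Lambda=\frac1{\sqrt m\,\ell}\le1+2\sqrt m\cot r.$$
Since $v\le\frac12\sin^mr$, we have
$$\Lambda^2\lesssim\log(1/v)\qquad\text{when }r\ge\pi/4.\tag{6}$$

### 5.1. The case $r\le\pi/4$ or $\alpha\ge v^6$

Let $G=(G_1,G')$ be a standard Gaussian vector in $\mathbb R\times\mathbb R^n$. Fix a small absolute constant $c_1\le1/8$. For $b\in[c_1\Lambda,2c_1\Lambda]$, put
$$\phi_b(t)=\mathbb E\,e^{b|G|\cos t},\qquad\text{so that}\qquad J=e^{b^2/2}.$$
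We check the hypotheses of Lemma 9.

*Hypothesis 1.* The integral equals $e^{b^2\cos^2x/2}\,\mathbb E\,e^{b|G'|\sin x}$. The required expansion follows from $b\sqrt n\,\ell\lesssim1$.

*Hypothesis 2, for $r\le\pi/4$.* Under the law tilted by $e^{b|G|}$, integration by parts gives $\mathbb E_b|G|^2=n+1+b\,\mathbb E_b|G|$. Hence $\mathbb E_b|G|\le b+\sqrt{n+1}$, and Jensen's inequality yields
$$\frac{\phi_b(2r)}{\phi_b(0)}\ge e^{-2r^2b(b+\sqrt{n+1})}\ge e^{-Cc_1m}.$$
Also $V(2r)\ge2^{m/2}v$. For small $c_1$ we get $J\ge\phi_b(2r)V(2r)\ge\phi_b(0)v$, which suffices.

*Hypothesis 2, for $r\ge\pi/4$ and $\alpha\ge v^6$.* We have $\|\phi_b(d_o)\|_{26}\le\|e^{bG_1}\|_{26}=e^{13b^2}$. By Hölder's inequality and (6), for small $c_1$,
$$\int_B\phi_b(d_o)\le(\alpha^2v)^{25/26}e^{13b^2}\le\alpha^2v^{1/2}e^{13b^2}\le\alpha^2.$$

*Hypothesis 3.* Take $T=\{t:-2/\sqrt n\le\cot t\le\cot r\}$. Then
$$\int_T|\phi_b'|\,p=bJ\;\mathbb E\Big[|G'|\,;\,-\tfrac2{\sqrt n}\le\tfrac{G_1+b}{|G'|}\le\cot r\Big].$$
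The event contains $\{-1\le G_1\le-\frac12,\ |G'|\ge\frac12\sqrt n\}$. So the integral is $\gtrsim b\sqrt nJ\asymp J/\ell$.

We now use Herbst's argument. The function $\Phi(x)=|x|\cos\tau(x/|x|)$ on $\mathbb R^{n+1}$ has $|\nabla\Phi|=1$ almost everywhere. By Lemma 9,
$$K(b):=\log\int e^{b\Phi}d\gamma-\frac{b^2}2=O(\alpha^2)\qquad\text{on }[c_1\Lambda,2c_1\Lambda].$$
The probability density proportional to $e^{b\Phi}$ has logarithmic Sobolev deficit exactly $K(b)-bK'(b)$. By the mean value theorem, this is $O(\alpha^2)$ for some $b$.

Thus (LS) gives $\|e^{b\Phi}-Ae^{z\cdot x}\|_{L^1(\gamma)}\lesssim\alpha J$. Integrating out $|x|$ produces the function $g$ required in Lemma 9. Hence $a(F)\lesssim\alpha\ell$.

### 5.2. The case $r\ge\pi/4$ and $\alpha\le v^6$

Put $W=\cos\tau$, so that $|\nabla W|^2+W^2=1$ almost everywhere.

**Step 1: a rough linear approximation.** We claim that for some $o\in S^n$, the function $\psi=W-o\cdot x$ satisfies
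$$\int\big(|\nabla\psi|^2+n\psi^2\big)\lesssim\alpha^{3/2}.\tag{7}$$

The two sides of (3) define measures $\mu\le\bar\mu$ on $\mathbb R$, whose masses differ by $\sigma_0-1=O(\alpha^2)$. Direct computation gives
$$\int\cos^2t\,d\bar\mu\ge\frac1{n+1},\qquad\Big|\int\cos t\,d\bar\mu\Big|\lesssim\frac\alpha{\sqrt n},\qquad\int\cos^8t\,d\bar\mu\lesssim n^{-4}.$$
Applying Hölder's inequality to $\bar\mu-\mu$, we obtain $|\int W|\lesssim\alpha/\sqrt n$ and
$$\int\big(|\nabla W|^2-nW^2\big)=1-(n+1)\int W^2\le C\alpha^{3/2}.$$

Let $y\cdot x$ be the degree-one component of $W$. The next eigenvalue of $S^n$ is $2(n+1)$, so (7) holds for $W-y\cdot x$. Since $\int(|\nabla W|^2+W^2)=1$, we have $|y|=1+O(\alpha^{3/2})$. Take $o=y/|y|$.

**Step 2: a Hessian bound.** Define $t_*$ by $\cos(r+t_*)=-\ell/4$, and let $\Omega=\{r<\tau<r+t_*\}$. The function $\tau$ is locally semiconcave on $\Omega$. Hence
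$$\mathcal D=|D^2W+W\,\mathrm{Id}|$$
is a measure on $\Omega$, where we use the Hilbert–Schmidt norm. We claim that
$$\int_\Omega\frac{d\mathcal D}{p(\tau)}\lesssim\alpha.\tag{8}$$

For $x\in\Sigma$, let $t_x$ be the outward cut distance. Put
$$k_i=\kappa_i-\cot\varrho,\qquad k=\Big(\sum k_i^2\Big)^{1/2},\qquad L(t)=\frac{\sin t\,\sin\varrho}{\sin(\varrho+t)}.$$
Then $\sum k_i=0$ and $L$ is increasing. The normal Jacobian is
$$j=\theta\,\frac{p(\varrho+t)}{p(\varrho)},\qquad\theta=\prod_i(1+Lk_i).$$
Set $\theta=0$ for $t\ge t_x$. Then $\theta$ is nonincreasing in $t$ and starts at $1$. Write $\theta_*$ for its value at $t_*$.

The total volume lost in (3) is $O(\alpha^2)$, and $1-V(\varrho+t_*)\gtrsim1$. Therefore
$$\int(1-\theta_*)\,d\sigma\lesssim\alpha^2.\tag{9}$$

Before the cut point, the level sets of $\tau$ have principal curvatures $\cot(\varrho+t)+L'k_i/(1+Lk_i)$. So the absolutely continuous part of $\mathcal D$ has density at most
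$$C\sqrt m\,|\xi|+L'\Big(\sum_i\frac{k_i^2}{(1+Lk_i)^2}\Big)^{1/2}.\tag{10}$$
The first term is $O(\alpha)$ and contributes $O(\alpha)$ to (8).

For the second term, put $\omega(u)=\min\{|u|,u^2\}$. We have $(1+u)e^{-u}\le e^{-c\omega(u)}$ for $u>-1$, and $\sum\omega(Lk_i)\ge\omega(Lk)$. Since $\sum k_i=0$, it follows that
$$\theta\le e^{-c\omega(Lk)},\qquad\frac\theta{1+Lk_i}\lesssim e^{-c\omega(Lk)}.$$
Along each ray, the integral of the second term of (10) against $\theta\,dt$ is thus
$$\lesssim\int_0^{kL(t_*)}e^{-c\omega(u)}du\lesssim\min\{1,kL(t_*)\}\lesssim\sqrt{1-\theta_*}.$$
By (9) and $p(\varrho+t)\asymp p(r+t)$, its contribution to (8) is $O(\alpha)$.

Finally, the singular part of $D^2\tau$ is negative semidefinite. Its norm is therefore at most $-\Delta^s\tau$, where $\Delta^s\tau$ is the singular part of the Laplacian. Take $f=\chi/p$ with $\chi\in C_c^\infty((r,r+t_*);[0,1])$. Integration by parts gives
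$$\begin{aligned}-\int f(\tau)\,d\Delta^s\tau&=\int\big(f'(\tau)+f(\tau)\Delta^{ac}\tau\big)\\&=\int_\Sigma\int_0^{t_x}\partial_t\big(f(r+t)\,j\big)\,dt\,d\mathcal H^m\lesssim\sigma\{t_x<t_*\}\lesssim\alpha^2.\end{aligned}$$
Letting $\chi\uparrow1$ proves (8).

**Step 3: a sharp approximation on a band.** Put $w=\ell/100$. The interval $(-\ell/4,\cos r)$ has length $\asymp1/(m\ell)$. It therefore contains $\gtrsim1/(m\ell^2)$ disjoint intervals $(z-6w,z+6w)$. By (8), one of them satisfies
$$\mathcal D\{|W-z|<6w\}\lesssim m\alpha\ell\,|U|,\qquad U:=\{x:|o\cdot x-z|<4w\}.$$
Here we used $|U|\asymp\ell\,p(\arccos z)$, which also shows that $|U|\gtrsim v$.

Up to absolute factors in the metric and in the normalized measure, $U$ is the product of $S^m$ and an interval of length $O(m^{-1/2})$. The Cheeger constant of $S^m$ is $\gtrsim\sqrt m$. Writing $f_U$ for the mean of $f$ over $U$, we obtain
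$$\int_U|f-f_U|\lesssim m^{-1/2}|Df|(U).\tag{11}$$
This also holds for vector-valued $f$ with the Hilbert–Schmidt norm: apply it to $G\cdot f$ and average over a Gaussian vector $G$.

Choose $\chi\in C_c^\infty(-2w,2w)$ with $\chi(t)=t$ on $[-w,w]$, $|\chi'|\lesssim1$ and $|\chi''|\lesssim1/w$. Put $\tilde\psi=\chi(\psi)$ and $Y=\nabla\tilde\psi+\tilde\psi\,x\in\mathbb R^{n+1}$. Then, on $U$,
$$DY=\chi'(\psi)\,(D^2W+W\,\mathrm{Id})+\chi''(\psi)\,\nabla\psi\otimes\nabla\psi+\big(\chi(\psi)-\psi\chi'(\psi)\big)\mathrm{Id}.$$
By (7), (6) and $\alpha\le v^6$,
$$|DY|(U)\lesssim m\alpha\ell|U|+\alpha^{3/2}/\ell\lesssim m\alpha\ell|U|.$$

The gradient of $\tilde\psi-Y_U\cdot x$ is the tangential part of $Y-Y_U$. Two applications of (11) therefore give
$$\int_U|\tilde\psi-\zeta|\lesssim\alpha\ell|U|,\qquad\zeta(x):=\tilde\psi_U+Y_U\cdot(x-x_U).\tag{12}$$

**Step 4: conclusion.** By (7), $|Y_U|^2+n\tilde\psi_U^2\lesssim\alpha^{3/2}/v$. Also $|x_U|\lesssim\Lambda/\sqrt m$. Chebyshev's inequality on the whole sphere shows that the set $N=\{|\psi|>w\}\cup\{|\zeta|>w\}$ satisfies
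$$|N|\lesssim\Lambda^4\alpha^{3/2}/v\lesssim\alpha v.$$

Let $C_t$ be the cap $\{o\cdot x+\zeta>t\}$. For $|t-z|<w$, the set $\{W>t\}\Delta C_t$ is contained in $U\cup N$. Hence (12) gives
$$\int_{z-w}^{z+w}|\{W>t\}\Delta C_t|\,dt\le2w|N|+\int_U|\tilde\psi-\zeta|\lesssim\alpha\ell|U|.$$
So for some such $t=\cos R$, we have $|F_R\Delta C_t|\lesssim\alpha\ell\,p(R)$.

By (3) and $\alpha\le v$,
$$|F_R|\le\sigma_0V(R+\alpha\ell)\le V(R)+C\alpha\ell\,p(R).$$
Thus $|F_R\setminus B_R(o')|\lesssim\alpha\ell\,p(R)$, where $o'$ is the centre of $C_t$. Since $\ell(R)\gtrsim\ell$, Lemma 6 completes the spherical case.

## 6. Hyperbolic space

We use the hyperboloid model $\{(x_0,x'):x_0^2-|x'|^2=1,\ x_0>0\}$.

### 6.1. The case $r\le1/20$

Let $N_0=\lceil n/(20r^2)\rceil$, so that $N_0\ge20n$. For integers $N\in[N_0,2N_0]$, put $\phi_N=\cosh^{-N}$ and $J_N=\int\phi_Np$. We check the hypotheses of Lemma 9.

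Under the probability measure $\phi_Np\,dt/J_N$, the variable $\tanh^2t$ has the Beta distribution with parameters $n/2$ and $(N-n+1)/2$. Its $k$-th moment is at most $(n/N)^k(2k-1)!!$. Hence $\sqrt{N/n}\,\tanh t$ has a bounded exponential moment. Moreover,
$$\frac{\phi_N(t-x)}{\phi_N(t)}=\exp\big(Nx\tanh t+O(Nx^2)\big),\qquad N\ell\asymp\sqrt{N/n},\qquad N\ell^2\lesssim1.$$
This gives hypothesis 1.

Next,
$$J_N\ge\phi_N(2r)V(2r)\ge e^{-2Nr^2}2^nV(r)\ge2V(r).$$
Since $\phi_N\le1$, hypothesis 2 follows. So does hypothesis 3, because $\ell(t)$ is increasing and
$$\int_r^\infty|\phi_N'|\,p\ge N\tanh r\,\big(J_N-V(r)\big)\gtrsim J_N/\ell.$$

Lemma 9 now gives $q_N:=J_N^{-1}\int\phi_N(\tau)=1+O(\alpha^2)$. By telescoping, some $N\in[N_0+2,2N_0]$ satisfies
$$q_{N-2}/q_N\le1+C\alpha^2/N.$$

Consider the map
$$H^n\times S^{N-n}\to S^N,\qquad(x,\vartheta)\mapsto(x',\vartheta)/x_0.$$
It is conformal with factor $1/x_0$, and its image has full measure. The product has scalar curvature $(N-1)(N-2n)$.

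The function $f=(\cosh\tau)^{-(N-2)/2}$ belongs to $H^1$ of the product. By cutoff approximation and conformal invariance, $u=x_0^{(N-2)/2}f$ belongs to $H^1(S^N)$, and its conformal energy is $|S^{N-n}|$ times
$$\int_{H^n}\Big(|\nabla f|^2+\frac{(N-2)(N-2n)}4f^2\Big)=\frac{N-2}4J_N\big[2(N-1)q_{N-2}-(N-2)q_N\big].$$
Here we used $|\nabla\tau|=1$ and $J_N/J_{N-2}=(N-n-1)/(N-1)$.

When $F$ is a ball, $Q(u)=1$ and all $q_N$ equal $1$. Hence in general
$$Q(u)=q_N^{2/N}\Big[1+\frac{2(N-1)}N\Big(\frac{q_{N-2}}{q_N}-1\Big)\Big]\le1+\frac{C\alpha^2}N.$$

By (S), $\phi_N(\tau)$ is within relative $L^1$ distance $C\alpha$, on the product, of a function
$$A(x_0-z'\cdot x'-z''\cdot\vartheta)^{-N}.$$
Now $x_0-z'\cdot x'$ is a positive multiple of $\cosh d_o(x)$ for some $o$. Averaging over $\vartheta$ gives the function $g$ of Lemma 9, and so $a(F)\lesssim\alpha\ell$.

### 6.2. The case $r\ge1/20$ and $n\ge3$

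Here $\ell\asymp1/m$. Let $dy$ be the uniform probability measure on the ideal boundary $S^m$. For compact $G$, define
$$\beta_G(y)=\min_{x\in G}\,(x_0-x'\cdot y).$$
This function is positive and semiconcave. For a single point $o$, we have $\int\beta_o^{-m}dy=1$ and $\beta_{B_r(o)}=e^{-r}\beta_o$.

The point $(\cosh t,y\sinh t)$ has distance $t+\log\beta_G(y)+o(1)$ from $G$, uniformly in $y$ as $t\to\infty$. Hence $|G^t|/V(t)\to\int\beta_G^{-m}dy$, and concentration gives
$$e^{m\,r(G)}\le\int\beta_G^{-m}dy.\tag{13}$$

Write $\beta=\beta_F$. It suffices to find $o$ with
$$\int\big|e^{-mr}\beta^{-m}-\beta_o^{-m}\big|\,dy\lesssim\alpha.\tag{14}$$
Indeed, (13) applied to $F\cup B_r(o)$ then gives $r(F\cup B_r(o))\le r+C\alpha/m$.

We use the hyperbolic Gauss map, which goes back to Epstein; see [EGM]. If $x$ attains the minimum defining $\beta(y)$, an exterior horoball touches $F$ at $x$. So $x\in\Sigma$, all $\kappa_i\ge-1$, and
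$$x+\nu=(1,y)/\beta(y).$$
The map $x\mapsto x+\nu$ into the light cone stretches the principal directions by the factors $1+\kappa_i$. Where it is an immersion, the Gauss equation shows that the induced metric has scalar curvature
$$(m-1)\sum_i\frac{\kappa_i-1}{\kappa_i+1}.$$

On the other hand, the scalar curvature of $\beta^{-2}g_{S^m}$ is $m(m-1)S$, where
$$S=\beta^2+\tfrac2m\beta\Delta\beta-|\nabla\beta|^2$$
is defined almost everywhere. By Sard's theorem, almost every $y$ is a regular value of the Gauss map $x\mapsto y$. At such $y$, the local inverse defines a smooth function touching $\beta$ from above. Using this and the concavity of $(\kappa-1)/(\kappa+1)$, we get almost everywhere
$$S\le\frac1m\sum_i\frac{\kappa_i-1}{\kappa_i+1}\le\frac{\coth\varrho-1}{\coth\varrho+1}=e^{-2\varrho}.\tag{15}$$

Also $\prod(1+\kappa_i)\le e^{m\varrho}/\sinh^m\varrho$. The area formula, (13) and Lemma 8 yield
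$$\int S_+^{m/2}\beta^{-m}dy\le\sigma_0\le1+C\alpha^2,\qquad1\le e^{-mr}\int\beta^{-m}dy\le1+C\alpha.\tag{16}$$

Suppose that $m\ge3$, and put $u=\beta^{-(m-2)/2}$. The singular part of $\Delta\beta$ is nonpositive, so integration by parts gives
$$\int\Big(\frac4{m(m-2)}|\nabla u|^2+u^2\Big)dy\le\int S\beta^{-m}dy.$$
By Hölder's inequality and (16), $Q(u)\le\sigma_0^{2/m}\le1+C\alpha^2/m$. Now (S) and (16) give (14).

Suppose that $m=2$, and define $h$ by $e^{h}=e^{-r+\alpha\ell}/\beta$. By (15), (16) and semiconcavity, the next lemma applies with $\delta=C\alpha$ and gives (14).

**Lemma 10.** Let $h$ be Lipschitz on $S^2$. Suppose that $1-\Delta h\le e^{2h}$ as distributions and $\int e^{2h}dy\le1+\delta$, with $\delta$ sufficiently small. Then $\|e^{2h}-\beta_o^{-2}\|_1\lesssim\delta$ for some $o$.

*Proof.* The statement is Möbius invariant. By Hersch's normalization we may assume $\int y\,e^{2h}dy=0$. Every cap of radius $\pi/3$ then carries at most $2/3$ of the mass.

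Suzuki's inequality [S] states that if $-\Delta w\le e^w$ on a planar disc $B$ centred at $0$, and $\int_Be^w<8\pi$, then
$$w(0)\le\frac1{|\partial B|}\int_{\partial B}w-2\log\Big(1-\frac1{8\pi}\int_Be^w\Big).$$
It extends to continuous subsolutions by mollification. Apply it in stereographic coordinates, with $e^w$ equal to twice the area density of $e^{2h}g_{S^2}$. Averaging over caps of radius between $\pi/6$ and $\pi/3$, and using Jensen's inequality, we obtain $h\le C$.

Write $\Delta h=1-e^{2h}+\mu$, where $\mu\ge0$ has mass at most $\delta$. Then $\int e^{2h}\ge1$, so these functions $h$ form a precompact set in $L^2$. Any limit as $\delta\to0$ solves $1-\Delta h=e^{2h}$ and is bounded above. It is therefore smooth and defines a Möbius image of the round metric. The normalization forces this limit to be zero. Hence $\|h\|_2\to0$ uniformly as $\delta\to0$.

Put $e_h=e^{2h}-1-2h$, so that $|e_h|\lesssim h^2$. We have
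$$(\Delta+2)h=\mu-e_h,\qquad2\int y\,h\,dy=-\int y\,e_h\,dy.$$
Finite measures embed in $H^{-2}(S^2)$, and the kernel of $\Delta+2$ consists of the linear functions. Thus $\|h\|_2\lesssim\delta+\|h\|_2^2$. It follows that $\|e^{2h}-1\|_1\lesssim\|h\|_2\lesssim\delta$. ∎

### 6.3. The case $r\ge1/20$ and $n=2$

The boundary consists of smooth closed curves of curvature $\coth\varrho>1$. Hence $F$ has no holes and is a union of $k$ convex discs. By Gauss–Bonnet and (2),
$$2\pi k=\int_\Sigma\coth\varrho-V(r)\le2\pi(1+C\alpha),$$
so $k=1$.

By Blaschke's rolling theorem in $H^2$ [K], a convex disc with boundary curvature at least $\coth(r+\alpha\ell)$ lies in a ball of radius $r+\alpha\ell$. Hence $a(F)\lesssim\alpha\ell$.

This completes the proofs of Proposition 7 and Theorem 1. ∎

## 7. Concentration and diameter

### Proof of Theorem 2

Put $a=a(E)$ and $e=r(E^\rho)-r-\rho$. We may assume $a>0$ and $e\le c_2a$, where $c_2$ is a small absolute constant. Let $\rho'\le\rho$ be maximal subject to
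$$ma\int_r^{r+\rho'}s^{-2}\le1.$$
Then $\ell(t)\gtrsim a$ on $[r,r+\rho']$. In $\mathbb R^n$ and $H^n$ this holds because $\ell$ is increasing. On $S^n$, it follows from $1/\ell\le\sqrt m+2m|\cot|$ and $\cot'=-s^{-2}$.

The function $R(t)=r(E^t)$ is absolutely continuous and takes values in $[r+t,r+t+e]$. By the coarea formula and Theorem 1, for almost every $t\le\rho'$,
$$R'(t)-1\ge\frac{P(E^t)}{p(R(t))}-1\gtrsim\frac{m\,a(E^t)^2}{s(r+t)^2}.\tag{17}$$

If $a(E^t)\le c_2a$ for some $t\le\rho'$, Lemma 6 gives $a\le Cc_2a$. This is impossible for small $c_2$. Integrating (17), we conclude that
$$e\gtrsim ma^2\int_r^{r+\rho'}s^{-2}=\min\Big\{a,\ \frac{ma^2s(\rho)}{s(r)s(r+\rho)}\Big\}.\qquad∎$$

### Proof of Theorem 3

We may assume that $\varepsilon$ is small. Passing to the closure adds volume at most $\varepsilon V(R)$, so we may take $X$ compact. Put $r=r(X)$ and $\ell=\ell(R)$. Then $0\le R-r\lesssim\varepsilon\ell$.

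**The cases $\mathbb R^n$, $S^n$, and $H^n$ with $R\le1$.** As in [BS], the isodiametric inequality for $X^\rho$ gives $r(X^\rho)\le R+\rho$, provided $R+\rho<\pi/2$ on the sphere. The minimum in Theorem 2 is comparable to its second term, since $m\,a(X)\operatorname{ct}(r)\lesssim1$. Thus
$$m\,a(X)^2\int_R^{R+\rho}s^{-2}\lesssim\varepsilon\ell.$$
As $\rho$ increases to its upper limit, the integral becomes comparable to $\operatorname{ct}R$. Since $m\ell\operatorname{ct}R\asymp\lambda$, we get $a(X)\lesssim\ell\sqrt{\varepsilon/\lambda}$. This proves the claim.

**The case $H^n$ with $R\ge1$.** We use the Blaschke–Santaló inequality for star bodies [L]. It states that a star body in $\mathbb R^n$ with centroid $0$, radial function $\rho$ and support function $h$ satisfies
$$\int\rho^n\,dy\int h^{-n}dy\le1.$$

The section $\zeta=(1,y)/\beta_X(y)$ of the light cone, and its induced measure $\beta_X^{-m}dy$, do not depend on the base point of $H^n$. Choose the base point $o$ to minimize the proper function
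$$o\mapsto\int\langle o,\zeta\rangle^2\beta_X^{-m}dy,$$
where $\langle\cdot,\cdot\rangle$ is the Lorentz product. Then $\int y\,\beta_X^{-n-1}dy=0$. So the star body $L$ with radial function $\rho=e^{-R}/\beta_X$ has centroid $0$.

By (13) and $V'\ge mV$,
$$\int\rho^mdy\ge e^{m(r-R)}\ge1-\varepsilon.$$
Hence the support function $h$ of $L$ satisfies $\int h^{-n}dy\le1+C\varepsilon$.

For every point $x$, we have $\beta_x(y)\beta_x(y')\ge|y-y'|^2/4$, because chordal distances seen from $x$ are at most $2$. For $x,\tilde x\in X$ we also have $\beta_{\tilde x}\ge e^{-2R}\beta_x$. Therefore
$$\rho(y)\rho(y')|y-y'|^2\le4.$$
For a unit vector $\vartheta$, we have $(y\cdot\vartheta)(-y'\cdot\vartheta)\le|y-y'|^2/4$. It follows that $h(\vartheta)h(-\vartheta)\le1$, and so $\int\log h\,dy\le0$. With $f=h^{-n}$, we obtain
$$\tfrac12\int(1-f)_+^2\,dy\le\int(f-1-\log f)\,dy\le C\varepsilon.$$

Let $K$ be the convex hull of $L$, $-L$ and the unit ball. Then
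$$\int h_K^{-n}dy\ge1-2\int(1-f)_+dy\ge1-C\sqrt\varepsilon.$$
The Blaschke–Santaló inequality for $K$ gives $\int\max\{\rho,1\}^mdy\le1+C\sqrt\varepsilon$. By (13),
$$r(X\cup B_R(o))\le R+C\sqrt\varepsilon/m.$$
Since $\ell\asymp1/m$, the theorem follows. ∎

### Proof of Corollary 4

In this proof, constants may depend on $M,n,R$. For the outer inclusion we may assume that $X$ is compact. Fix a small $t_0>0$.

By the coarea formula, as in (17), some $G=X^t$ with $t\in[t_0,2t_0]$ has isoperimetric deficit $O(\varepsilon)$. Theorem 1 gives $|G\Delta B_{R+t}(o)|\lesssim\sqrt\varepsilon$ for some $o$.

Since $G$ is the union of the $t$-balls centred in $X$, this estimate and the volume assumption force $X\to B_R(o)$ in the Hausdorff distance as $\varepsilon\to0$. Consequently $\partial G$ is a radial graph $R+t+u$ over $S^m$, with $\|u\|_{W^{1,\infty}}$ small. Expanding the perimeter gives
$$\|\nabla u\|_2^2\lesssim\varepsilon+\|u\|_2^2.$$
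Since $\|u\|_1^2\lesssim\varepsilon$, interpolation yields $\|u\|_{H^1}^2\lesssim\varepsilon$.

Let $h_0=(\max_Xd_o-R)_+$. If $h_0>0$, the $t$-ball about a farthest point shows that $u\ge h_0/2$ on a cap of radius $c\sqrt{h_0}$. The $H^1(S^m)$-capacity of this cap is of order $1$, $1/\log(1/h_0)$ or $h_0^{(n-3)/2}$, for $n=2$, $n=3$ or $n\ge4$ respectively. Since $h_0^2$ times this capacity is $O(\varepsilon)$, the outer inclusion follows.

As in [MPP], the set $X\cup B_{R-h_0}(o)$ has diameter at most $2R$. Hence $|B_{R-h_0}(o)\setminus X|\le\varepsilon V(R)$. A half-space disjoint from $X$ therefore cuts from this ball a cap of depth $O(\varepsilon^{2/(n+1)})$. This gives the inner inclusion. ∎

### Proof of Corollary 5

By approximation, assume that $E$ is bounded and smooth. Apply Theorem 1 to
$$E_n=\{x\in S^n:\sqrt n\,(x_1,\dots,x_k)\in E\}.$$
With normalized measure, $|E_n|\to\gamma(E)$, $P(E_n)/\sqrt n\to P_\gamma(E)$, and $p(r(E_n))/\sqrt n\to P_\gamma(H)$.

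After rotations preserving $E_n$, the centres of the optimal caps lie in $\mathbb R^{k+1}$. Along a subsequence, we obtain the asserted bound for $E\times\mathbb R$ and a half-space in $\mathbb R^{k+1}$. Some $k$-dimensional slice of this half-space is at least as close to $E$. Adjusting its measure to $\gamma(E)$ at most doubles the distance. ∎

## 8. Optimality

Let $u$ be a spherical harmonic of degree $2$ or $3$ on $S^m$, with $\int u^2dy=1$. Consider a set $E_\delta$ with radial function $r+\delta u+O(\delta^2)$. As $\delta\to0$,
$$a(E_\delta)=\delta\min_z\|u-z\cdot y\|_1+o(\delta)\asymp\delta.$$
The constants are absolute because the $L^1$ and $L^2$ norms of polynomials of degree at most $3$ on spheres are uniformly equivalent, by hypercontractivity [MW].

**Theorems 1 and 2.** Take degree $2$, so that $\int|\nabla u|^2dy=2n$, and radial function $r+\delta u$, adjusted by a constant to fix the volume. Then
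$$\frac{P(E_\delta)}{p(r)}-1=\frac{\delta^2}{2s(r)^2}\int\big(|\nabla u|^2-mu^2\big)dy+o(\delta^2)=\frac{(n+1)\delta^2}{2s(r)^2}+o(\delta^2).$$
This matches Theorem 1.

The parallel sets have radial functions $r+t+\delta u+O(\delta^2)$ in $C^1$, and the first inequality in (17) is an equality for them. Integrating in $t$ gives the quadratic term of Theorem 2.

**Theorem 3.** Take degree $3$, so that $u$ is odd and $\int|\nabla u|^2dy=3(n+1)$. Use the radial function
$$R+\delta u-\tfrac12\delta^2\operatorname{ct}(R)\,|\nabla u|^2.$$
Two points at radii $\rho_1,\rho_2$ near $R$, making an angle $\pi-\varphi$ with $\varphi$ small, are at distance
$$\rho_1+\rho_2-(1+o(1))\frac{\varphi^2}{4\operatorname{ct}R}.$$
Maximizing in $\varphi$ shows that the diameter is at most $2R+o(\delta^2)$. Subtracting a constant $o(\delta^2)$ from the radial function makes it at most $2R$. The volume is
$$V(R)-(n+2)\operatorname{ct}(R)\,p(R)\,\delta^2+o(\delta^2).$$
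Thus $\varepsilon\asymp\lambda\,(\delta/\ell(R))^2$, while the relative distance to the nearest ball of radius $R$ is $\asymp\delta/\ell(R)$. This matches Theorem 3.
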